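\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dcut}{\delta_\square}
\newcommand{\hcut}{\hat\delta_\square}
\newcommand{\defeq}{\coloneqq}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
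\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Nearly optimal permutations for the cut distance]{On the existence of nearly optimal permutations\\ for the cut distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cut distance between two graphs with the same number of vertices is the value of a quadratic optimization problem over transport plans between their vertex sets. Restricting this problem to permutations gives a larger value, and it is an open question in the theory of graph limits how much larger it can be. Lov\'asz conjectured a factor $2$ for simple graphs, while Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi bounded the second value by a multiple of the power $1/67$ of the first. We prove that the ratio of the two values is bounded by an absolute constant, for all graphs and all real edge weights. The proof dominates the problem by one with a Hilbertian kernel, the effective resistance of an auxiliary network, and rounds a plan by means of an inequality on effective resistances. We also show that the best constant is strictly larger than $2$ for weighted graphs with loops. We do not decide whether $2$ suffices for simple graphs.

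\vspace{2mm}
\noindent\textsc{Keywords.} Cut distance $\cdot$ Graph limits $\cdot$ Monge map $\cdot$ Gromov--Wasserstein $\cdot$ Effective resistance

\vspace{2mm}
\noindent\textsc{Mathematics Subject Classification.} 05C60 $\cdot$ 05C21 $\cdot$ 49Q22 $\cdot$ 90C27
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To compare two graphs whose vertices carry no common labels, one first aligns the vertex sets and then measures how much the edges disagree. When the disagreement is measured in the cut norm of Frieze and Kannan \cite{FK99}, the result is the \emph{cut distance}. This is the basic metric of the limit theory of dense graphs, where it governs subgraph densities, sampling and property testing \cite{BCL08,Lov12}. Like the Gromov--Wasserstein distance \cite{Mem11}, it is defined by a problem that is quadratic in the alignment.

An alignment can be a permutation, in the spirit of Monge, or a transport plan that splits vertices, in the spirit of Kantorovich. The theory is built on plans, whereas statements about finite graphs usually call for permutations. The choice does not affect the value of a linear transport problem between uniform measures, by Birkhoff's theorem. Nor does it affect the cut distance between kernels on $[0,1]$ \cite{Jan13}. For finite graphs, however, plans can do strictly better than permutations. Lov\'asz \cite[\S8.1 and \S9.4]{Lov12} conjectured that they never gain more than a factor $2$. To our knowledge, it was not known whether the gain is bounded at all.

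In this work, we prove that it is bounded by an absolute constant. Our argument bears a resemblance to the approach of Dumont, Lacombe and Vialard \cite{DLV22} to the existence of Gromov--Monge maps. They use a Hilbertian kernel to trade a quadratic problem for a linear one, and then build a map fiber by fiber. The cut distance comes with neither a Hilbertian kernel nor fibers, and we construct both from a given plan. The problem is formulated in Section~\ref{sec:problem}, earlier results are reviewed in Section~\ref{sec:related}, and ours are listed in Section~\ref{sec:outline}.

\medskip
\noindent\textbf{Notation.}
We write $[n]\defeq\{1,\dots,n\}$, $J$ for the all-ones matrix, and $\|N\|_{\infty\to1}$ for the maximum of $|s^\top Ns'|$ over vectors $s,s'$ with entries in $[-1,1]$. Let $V$ be a finite set. For $a\in\RR^V$ and $S\subset V$, we set $a(S)\defeq\sum_{v\in S}a(v)$.
A \emph{weight} is a non-negative function $w$ on the unordered pairs of distinct points of $V$, and $w(S,T)$ is the total weight of the pairs between two disjoint sets. The \emph{components} of $w$ are those of the graph $(V,\supp w)$.
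A \emph{flow} is an antisymmetric function $x:V\times V\to\RR$. Its divergence is $\dive x(u)\defeq\sum_vx(u,v)$, and $|x|$ is a weight.
Each pair $e$ is given a fixed orientation $(u,v)$, and we set $x_e\defeq x(u,v)$, $\beta_e\defeq\one_u-\one_v$ and $df_e\defeq f(u)-f(v)$, so that $\dive x=\sum_ex_e\beta_e$.
A flow with divergence $b$ is a \emph{plan} if $x(u,v)>0$ only when $b(u)>0>b(v)$.

\subsection{The cut distance problem}\label{sec:problem}

\subsubsection{Formulation}
We identify a weighted graph on $[n]$ with a real symmetric $n\times n$ matrix. Simple graphs are the matrices with entries in $\{0,1\}$ and zero diagonal.

\begin{definition}[Cut distances]\label{def:cut}
Let $A$ and $B$ be weighted graphs on $[n]$. For a doubly stochastic matrix $X$, let
\[
d_\square(A,B;X)\defeq\frac1{n^2}\max_{S,T\subset[n]^2}\Big|\sum_{(i,j)\in S}\ \sum_{(k,l)\in T}X_{ij}X_{kl}\,(A_{ik}-B_{jl})\Big|.
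\]
The \emph{cut distance} $\dcut(A,B)$ is the minimum of $d_\square(A,B;X)$ over all doubly stochastic matrices. We denote by $\hcut(A,B)$ the minimum over permutation matrices.
\end{definition}

If $X$ is the matrix of a permutation $\sigma$, then $d_\square(A,B;X)$ is the normalized cut norm of $(A_{ik}-B_{\sigma(i)\sigma(k)})_{i,k}$. The number $\dcut(A,B)$ is also the cut distance between the graphons of $A$ and $B$ \cite[Chapter~8]{Lov12}. Clearly $\dcut\le\hcut$.

\subsubsection{Relation with the Gromov--Wasserstein problem: Hilbertian kernels}\label{sec:hilbert}
The $L^2$-Gromov--Wasserstein problem minimizes $F(\pi,\pi)$ over plans $\pi$, where $F$ is a symmetric bilinear form. For Hilbertian costs, $F$ has a sign on differences of plans and the bilinear relaxation of the problem is tight \cite{Kon76,SVP21}. This is how a linear transport problem is obtained in \cite{DLV22}. It also explains why, between uniform measures on $n$ points, some permutation is optimal \cite{ML18}.

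To see what remains of this for the cut distance, we associate with a weight $w$ on $V$ the symmetric convex polytope
\[
Z(w)\defeq\{\dive x\mid |x|\le w\}=\Big\{\sum_es_ew_e\beta_e\ \Big|\ s_e\in[-1,1]\Big\}.
\]
Its support function is $f\mapsto\sum_ew_e|df_e|$, and $Z(w+w')=Z(w)+Z(w')$. We write $w\preceq w'$ when $Z(w)\subset Z(w')$. This relation follows from $w\le w'$ and is preserved by sums. For a symmetric matrix $M\in\RR^{V\times V}$, we define
\begin{equation}\label{eq:Mw}
\|M\|_w\defeq\max_{a,a'\in Z(w)}|a^\top Ma'|=\big\|(w_ew_{e'}\,\beta_e^\top M\beta_{e'})_{e,e'}\big\|_{\infty\to1}.
\end{equation}
This quantity is non-decreasing for $\preceq$ and homogeneous of degree $2$ in $w$.

Now let $V=U\sqcup U'$ consist of two copies of $[n]$, and let $b=\one_U-\one_{U'}$. Plans with divergence $b$ are doubly stochastic matrices, and integer plans are permutation matrices. Take the block diagonal matrix $M=A\oplus(-B)$. If $e$ joins $i\in U$ to $j\in U'$ and $e'$ joins $k\in U$ to $l\in U'$, then $\beta_e^\top M\beta_{e'}=A_{ik}-B_{jl}$. Since a vector of signs is a difference of two indicator vectors,
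\begin{equation}\label{eq:compare}
n^2\,d_\square(A,B;X)\le\|M\|_X\le4n^2\,d_\square(A,B;X).
\end{equation}
This matrix $M$ is indefinite in general. For a definite one, the bilinear problem \eqref{eq:Mw} simplifies.

\begin{proposition}[Tight relaxation for Hilbertian kernels]\label{prop:hilbert}
Suppose that $M_{uv}=\langle p_u,p_v\rangle$ for some points $(p_v)_{v\in V}$ of a real Hilbert space. Then
\[
\|M\|_w=\max_{a\in Z(w)}a^\top Ma=\Big(\sup_{|\theta|\le1}\ \sum_{\{u,v\}}w_{uv}\,|\langle\theta,p_u-p_v\rangle|\Big)^2 .
\]
\end{proposition}
\begin{proof}
The first equality is the Cauchy--Schwarz inequality. For the second, write $(a^\top Ma)^{1/2}=\sup_{|\theta|\le1}\sum_va(v)\langle\theta,p_v\rangle$ and use the support function of $Z(w)$.
\end{proof}

For a Hilbertian kernel, the square root of the objective is therefore a supremum of \emph{linear} transport costs. This supremum is convex in the plan rather than concave, so permutations need not be optimal, and a rounding argument will be required.

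\subsection{Related work}\label{sec:related}

\subsubsection{Permutations and plans for distances between graphs}
The closest earlier result is due to Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi.

\begin{proposition}[{\cite[Theorem~2.3]{BCL08}}]\label{prop:BCL}
If $A$ and $B$ are weighted graphs on $[n]$ with entries in $[-1,1]$, then $\hcut(A,B)\le32\,\dcut(A,B)^{1/67}$.
\end{proposition}

Further bounds are given in \cite[\S9.4]{Lov12}. Those that are linear in $\dcut$ involve either a factor polynomial in $n$ or an additive error that tends to zero with $1/n$. They leave a large gap with the expected answer.

\begin{conjecture}[Lov\'asz \cite{Lov12}]\label{conj}
Any two simple graphs on $[n]$ satisfy $\hcut\le2\,\dcut$.
\end{conjecture}

For the edit distance, Pikhurko \cite{Pik10} proved the analogous inequality with the factor $3$. The edit distance is a sum of local contributions. The cut distance is a maximum over exponentially many tests, and a single permutation has to pass all of them.

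\subsubsection{Thin matchings and effective resistances}
Anari, Charikar and Ramakrishnan \cite{ACR23} asked whether every doubly stochastic matrix $X$ admits a permutation $\sigma$ that crosses each cut of $U\sqcup U'$ at most a constant times as much as $X$ does. In our notation this reads $\sigma\preceq CX$, and it would imply our main result. We neither use nor prove it: our permutation depends on $M$ as well as on $X$.

Several of our tools have a history in nearby problems. Alon and Naor \cite{AN06} brought Grothendieck's inequality to bear on the cut norm. Rudelson and Vershynin \cite{RV07} estimated cut norms of random submatrices by symmetrization. Effective resistances measure the error made by sampling edges in the work of Spielman and Srivastava \cite{SS11}, and Anari and Oveis Gharan \cite{AO15} studied how to make them small in highly edge-connected graphs. Passing to a minimal set with small boundary is a classical device in connectivity problems, see for instance \cite{Lau05}.

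\subsection{Outline, contributions and perspectives}\label{sec:outline}

Section~\ref{sec:general} shows that a flow with integer divergence can be replaced by an integer flow, at the price of a constant factor in any prescribed bilinear cost (Theorem~\ref{thm:general}). The proof has three main ingredients: a rounding theorem in electrical networks (Theorem~\ref{thm:round}), a decomposition of flows into well-connected fibers (Proposition~\ref{prop:fibers}), and an inequality on effective resistances (Proposition~\ref{prop:resistance}). The tight relaxation for Hilbertian kernels also appears in \cite{DLV22}.

In Section~\ref{sec:applications}, we deduce our main result (Theorem~\ref{thm:cut}):
\[
\dcut\le\hcut\le C\,\dcut\qquad\text{for all weighted graphs, with $C$ an absolute constant.}
\]
This replaces the exponent $1/67$ of Proposition~\ref{prop:BCL} by the optimal exponent $1$, and proves Conjecture~\ref{conj} up to the value of the constant. We then give two consequences for Hilbertian costs. Finally, we show that the constant $2$ fails in the generality of our theorem (Proposition~\ref{prop:lower}). The standard facts that we use are stated in Appendix~\ref{app:standard}.

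Three questions remain. (1) Our constant is $2.4\cdot10^6$ and our lower bound uses loops and real weights, so Conjecture~\ref{conj} with its exact constant is still open for simple graphs. (2) We do not know if a similar theorem holds for hypergraphs, since Grothendieck's inequality is specific to bilinear forms. (3) It would be useful to turn the proof into an efficient rounding algorithm.

\section{Existence of integer flows for bilinear costs}\label{sec:general}

\subsection{Statement of the results}

The idea is the following. Given a flow $x$ with integer divergence $b$, we partition $V$ into fibers. Each fiber carries no net mass and is well connected by a weight $w$ that $x$ dominates up to a constant. We then dominate $M$ by a Hilbertian kernel, which comes from an electrical network supported on the fibers. In this network, we round $b$ to an integer flow. The rounding error is controlled by a sum of squared effective resistances, and the connectivity of the fibers keeps this sum bounded.

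We state two theorems. The first one holds for every kernel.

\begin{theorem}\label{thm:general}
Let $V$ be a finite set, $M\in\RR^{V\times V}$ a symmetric matrix, and $x$ a flow whose divergence $b$ is integer-valued. Then there exists an integer plan $\pi$ with divergence $b$ such that
\[
\|M\|_{|\pi|}\le C_0\,\|M\|_{|x|},\qquad C_0\defeq6\cdot10^5 .
\]
\end{theorem}

The second one concerns the kernels given by networks. Let $c$ be a weight, whose values we view as conductances, and let $\Ee(f)\defeq\sum_ec_e\,df_e^2$. We call $a\in\RR^V$ \emph{balanced} if it sums to zero on each component of $c$. On balanced vectors,
\[
\|a\|\defeq\sup\{\langle a,f\rangle\mid\Ee(f)\le1\}
\]
is a Euclidean norm. The \emph{effective resistance} between two points of the same component is $R(u,v)\defeq\|\one_u-\one_v\|^2$, and we write $R_e$ for $\|\beta_e\|^2$. We set
\[
\Phi(c)\defeq\sum_{e\in\supp c}c_eR_e^2 .
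\]
For a weight $w$ supported in $\supp c$, we define
\begin{equation}\label{eq:rad}
\rad(w)\defeq\max_{a\in Z(w)}\|a\|=\sup_{\Ee(f)\le1}\sum_ew_e|df_e|\le\Big(\sum_{e\in\supp c}\frac{w_e^2}{c_e}\Big)^{1/2}.
\end{equation}
The equality is obtained as in Proposition~\ref{prop:hilbert}, and the inequality by Cauchy--Schwarz. The function $\rad$ is non-decreasing and subadditive.

\begin{theorem}\label{thm:round}
For every weight $c$ and every balanced integer vector $b$, there exists an integer flow $y$ supported in $\supp c$ such that $\dive y=b$ and
\[
\rad(|y|)\le6\,\|b\|+7\,\Phi(c)^{1/2}.
\]
\end{theorem}

\begin{example}[Role of the fibers]
Take a path on four points with conductances $1,\eps,1$, and let $b=(1,-1,1,-1)$. Then $\|b\|^2=2$, while $\Phi(c)=2+1/\eps$ is arbitrarily large. The middle edge is useless for transporting $b$. It must be removed before Theorem~\ref{thm:round} is applied, which leaves two fibers.
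\end{example}

\subsection{Proof of Theorem~\ref{thm:round}}

All flows in this proof are supported in $\supp c$. Let $g\defeq\Phi(c)^{1/2}$. For a balanced integer vector $b$, let $\rho(b)$ be the minimum of $\rad(|y|)$ over the integer flows $y$ with divergence $b$. Such flows exist by Lemma~\ref{lem:flows}(ii). The minimum is attained because $\rad(|y|)\ge|y_e|R_e^{1/2}$ for every $e$. The proof has three steps.

\medskip
\noindent\textit{Step 1: Independent rounding.}
Let $x$ be the electrical flow of $b$, so that $\dive x=b$ and $\sum_ex_e^2/c_e=\|b\|^2$ (Lemma~\ref{lem:networks}). By \eqref{eq:rad} and Cauchy--Schwarz,
\[
\rad(|x|)\le\|b\|\qquad\text{and}\qquad\sum_e|x_e|R_e\le g\|b\| .
\]
Round each $x_e$ independently to $y_e\in\{\lfloor x_e\rfloor,\lceil x_e\rceil\}$, in such a way that $\EE y_e=x_e$. The sign of $y_e$ is never opposite to that of $x_e$. Hence $\EE|y_e|=|x_e|$ and $\Var|y_e|=\Var y_e\le|x_e|$.

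The random vector $b'\defeq b-\dive y=\sum_e(x_e-y_e)\beta_e$ is balanced and integer-valued. By independence,
\begin{equation}\label{eq:residual}
\EE\|b'\|^2=\sum_eR_e\Var y_e\le g\|b\| .
\end{equation}
To estimate $\rad(|y|)$, let $\tilde y$ be an independent copy of $y$, let $\xi_e\defeq|y_e|-|\tilde y_e|$, and let $(\eps_e)$ be independent uniform signs. The $\xi_e$ are independent and symmetric, and $\EE\xi_e^2\le2|x_e|$. We use Jensen's inequality, then symmetry, then the contraction principle (Lemma~\ref{lem:contraction}). With all suprema taken over $\Ee(f)\le1$, this gives
\begin{align*}
\EE\rad(|y|)-\rad(|x|)&\le\EE\sup_f\sum_e\xi_e|df_e|=\EE\sup_f\sum_e\eps_e|\xi_e|\,|df_e|\\
&\le\EE\sup_f\sum_e\eps_e|\xi_e|\,df_e=\EE\Big\|\sum_e\eps_e|\xi_e|\beta_e\Big\|\le\sqrt{2g\|b\|}.
\end{align*}
For every outcome we have $\rho(b)\le\rad(|y|)+\rho(b')$. Therefore
\begin{equation}\label{eq:onestep}
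\rho(b)\le\|b\|+\sqrt{2g\|b\|}+\EE\rho(b').
\end{equation}

\medskip
\noindent\textit{Step 2: Division of integer flows.}
The residual $b'$ need not be smaller than $b$, so \eqref{eq:onestep} cannot simply be iterated. The missing contraction comes from the Hilbertian structure.

\begin{lemma}\label{lem:divide}
For every integer $k\ge1$, one has $\rho(b)\le\rho(kb)/\sqrt k$.
\end{lemma}
\begin{proof}
Let $y$ be an integer flow with divergence $kb$. Applying Lemma~\ref{lem:flows}(ii) to $y/k$ gives an integer flow $y^1$ with divergence $b$, such that each $y^1_e$ lies between $0$ and $y_e$. Repeating this with $y-y^1$, and so on, we obtain integer flows $y^1,\dots,y^k$ with divergence $b$ and $\sum_i|y^i|=|y|$.

Choose $a_i\in Z(|y^i|)$ with $\|a_i\|=\rad(|y^i|)$. Every signed sum $\sum_i\pm a_i$ belongs to $Z(|y|)$. Averaging its squared norm over the signs yields
\[
\rad(|y|)^2\ge\sum_i\|a_i\|^2\ge k\,\rho(b)^2.\qedhere
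\]
\end{proof}

\noindent\textit{Step 3: Closing the estimate.}
Let $K$ be the supremum of $\rho(b)-6\|b\|$ over all balanced integer vectors. Applying Lemma~\ref{lem:flows}(ii) to the electrical flow shows that $\rho(b)\le\|b\|+\rad(\one_{\supp c})$, so $K$ is finite.

We now apply Step 1 to $4b$. By \eqref{eq:residual}, the corresponding residual satisfies
\[
\EE\rho(b')\le6\,\EE\|b'\|+K\le12\sqrt{g\|b\|}+K.
\]
Lemma~\ref{lem:divide} and \eqref{eq:onestep} then give
\[
\rho(b)\le\tfrac12\rho(4b)\le2\|b\|+(6+\sqrt2)\sqrt{g\|b\|}+\tfrac12K .
\]
Since $(6+\sqrt2)\sqrt{gt}-4t\le(6+\sqrt2)^2g/16\le\frac72g$ for all $t\ge0$, we get $K\le\frac72g+\frac12K$. Hence $K\le7g$, which is the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:general}}

We may assume that $b\neq0$.

\medskip
\noindent\textit{Step 1: Construction of the fibers.}

\begin{proposition}[Decomposition into fibers]\label{prop:fibers}
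Let $x$ be a flow with integer divergence $b$. There exists a weight $w$, supported on pairs of points of $\supp b$, such that:
\begin{enumerate}[(i)]
\item $w\preceq3|x|$;
\item $b\in Z(2w)$;
\item $w(Q,P\setminus Q)\ge\frac16$ for every component $P$ of $w$ and every $\varnothing\ne Q\subsetneq P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on the size of $W\defeq\supp b$, taking $w=0$ if $W$ is empty. By Lemma~\ref{lem:flows}(iii), we may assume that $x$ is supported on pairs of points of $W$. Let $\alpha\defeq|x|$, and let $\partial(Q)\defeq\alpha(Q,W\setminus Q)$ for $Q\subset W$. We have $|b(Q)|\le\partial(Q)$, and for disjoint sets
\begin{equation}\label{eq:cutid}
2\alpha(Q,Q')=\partial(Q)+\partial(Q')-\partial(Q\cup Q').
\end{equation}
Let $S\subset W$ be minimal for inclusion among the non-empty sets with $\partial(S)<\frac23$. It exists because $\partial(W)=0$. Since $b(S)$ is an integer, $b(S)=0$.

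\smallskip
\emph{Rerouting through $S$.} For $u\in S$, let $m(u)\defeq\sum_{v\notin S}x(v,u)$ be the net flow that enters $u$ from outside. Then $m(S)=-b(S)=0$. If $\varnothing\ne Q\subsetneq S$, then
\[
2|m(Q)|=|m(Q)|+|m(S\setminus Q)|\le\partial(S)<\tfrac23,
\]
whereas $\alpha(Q,S\setminus Q)>\frac13$ by \eqref{eq:cutid} and minimality. By Lemma~\ref{lem:flows}(i), there is a flow $t$ on $S$ with $|t|\le\alpha$ and $\dive t=m$. Among all such flows, choose one that minimizes the overload $\sum_e(|t_e|-\frac23\alpha_e)_+$.

Draw an arc $u\to v$ between two points of $S$ whenever $t(u,v)<\frac23\alpha_{uv}$. Let $P_1,\dots,P_r$ be the strongly connected components of this directed graph, ordered so that no arc goes from $P_i$ to $P_j$ when $i<j$. We claim that
\begin{equation}\label{eq:slack}
|t|\le\tfrac23\alpha\quad\text{on the pairs contained in some }P_i .
\end{equation}
Otherwise $t(u,v)<-\frac23\alpha_{uv}$ for some $u,v\in P_i$. Then $u\to v$ is an arc and $v\to u$ is not, so $u\to v$ lies on a simple directed cycle of length at least $3$. Adding a small amount of flow along this cycle preserves the constraints. It increases no term of the overload and decreases the term of $\{u,v\}$, a contradiction.

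\smallskip
\emph{The sets $P_i$ are fibers.} Let $S_i\defeq P_1\cup\dots\cup P_i$, with $S_0=\varnothing$. No arc leaves $S_i$, so
\[
\tfrac23\,\alpha(S_i,S\setminus S_i)\le\sum_{u\in S_i,\ v\in S\setminus S_i}t(u,v)=m(S_i).
\]
Moreover, $m(S_{i-1})\le\alpha(S_{i-1},W\setminus S)$ and $m(S_i)=-m(S\setminus S_i)\le\alpha(S\setminus S_i,W\setminus S)$. Therefore
\[
\alpha(P_i,S\setminus P_i)\le\alpha(S_{i-1},S\setminus S_{i-1})+\alpha(S_i,S\setminus S_i)\le\tfrac32\,\alpha(S\setminus P_i,W\setminus S).
\]
Adding $\alpha(P_i,W\setminus S)$ gives $\partial(P_i)\le\frac32\partial(S)<1$. In particular $b(P_i)=0$.

Now split $P_i$ into two non-empty sets $Q$ and $Q'$. By \eqref{eq:cutid} and the minimality of $S$, we have $2\alpha(Q,Q')\ge\frac43-1$, that is $\alpha(Q,Q')\ge\frac16$. If $b(Q)\ne0$, then $b(Q')=-b(Q)$ is a non-zero integer, and \eqref{eq:cutid} also gives
\[
2\alpha(Q,Q')\ge2|b(Q)|-1\ge|b(Q)|.
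\]
Let $w_S$ be the restriction of $\alpha$ to the pairs contained in some $P_i$. We have shown that $w_S$ satisfies (iii). By Lemma~\ref{lem:flows}(i), applied on each $P_i$, we also have $b\one_S\in Z(2w_S)$.

\smallskip
\emph{Gluing.} Let $x'$ be equal to $t$ on the pairs contained in $S$, and to $x$ elsewhere. Then $\dive x'=b\one_{W\setminus S}$, and \eqref{eq:slack} shows that $|x'|+\frac13w_S\le\alpha$. Let $w'$ be the weight that the induction hypothesis associates with $x'$. It is supported on pairs of points of $W\setminus S$, so $w\defeq w_S+w'$ satisfies (ii) and (iii). Finally, $w\preceq w_S+3|x'|\le3\alpha$.
\end{proof}

From now on, $w$ is the weight given by Proposition~\ref{prop:fibers}.

\medskip
\noindent\textit{Step 2: Construction of the Hilbertian kernel.}
Let $N$ be the symmetric matrix $(w_ew_{e'}\beta_e^\top M\beta_{e'})$ indexed by $\supp w$, so that $\|N\|_{\infty\to1}=\|M\|_w$. Grothendieck's theorem (Lemma~\ref{lem:groth}) provides two probability vectors on $\supp w$. We average them, and mix the result with a small multiple of the uniform vector. As $K_G<1.8$, this yields a probability vector $\lambda$ with positive entries such that
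\[
|s^\top Ns|\le1.8\,\|M\|_w\sum_e\lambda_es_e^2\qquad\text{for all }s.
\]
The norm of a symmetric bilinear form on a Euclidean space is attained on the diagonal. Hence
\begin{equation}\label{eq:groth}
|s^\top Ns'|\le1.8\,\|M\|_w\Big(\sum_e\lambda_es_e^2\Big)^{1/2}\Big(\sum_e\lambda_es_e'^2\Big)^{1/2}\qquad\text{for all }s,s'.
\end{equation}

Define conductances by $c_e\defeq w_e^2/\lambda_e$ on $\supp w$, and $c_e\defeq0$ elsewhere. The components of $c$ are those of $w$. Given a balanced vector $a$ with electrical flow $z$, set $s_e\defeq z_e/w_e$. Then $a=\sum_es_ew_e\beta_e$ and $\sum_e\lambda_es_e^2=\|a\|^2$. So \eqref{eq:groth} becomes
\begin{equation}\label{eq:dominate}
|a^\top Ma'|\le1.8\,\|M\|_w\,\|a\|\,\|a'\|\qquad\text{for all balanced }a,a'.
\end{equation}
Furthermore $\sum_ew_e^2/c_e=1$. By \eqref{eq:rad} and Proposition~\ref{prop:fibers}(ii), the vector $b$ is balanced and
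\begin{equation}\label{eq:normb}
\|b\|\le2 .
\end{equation}

\medskip
\noindent\textit{Step 3: Control of the resistances on each fiber.}
We have no information on $c$ beyond its total energy $\sum_ew_e^2/c_e$. The following inequality, valid in every network, makes this sufficient.

\begin{proposition}[Second moment of effective resistances]\label{prop:resistance}
Let $c$ be a connected weight on a finite set $P$. For every spanning tree $\mathcal T$ of the complete graph on $P$,
\[
\Phi(c)=\sum_ec_eR_e^2\le2\sum_{e\in\mathcal T}R_e .
\]
\end{proposition}

\begin{proof}
We use induction on $|P|$, both sides being zero when $|P|=1$. Let $v$ be a leaf of $\mathcal T$, with neighbor $p$. For $i\in P'\defeq P\setminus\{v\}$, write $c_i\defeq c_{vi}$ and $D\defeq\sum_ic_i>0$. Minimizing $\Ee(f)$ over the value $f(v)$ gives the energy of the connected weight
\[
c'_{ij}\defeq c_{ij}+c_ic_j/D\qquad\text{on }P'.
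\]
Hence $c$ and $c'$ define the same effective resistances on $P'$. Testing with $f=\one_v$ shows that $R(v,p)\ge1/D$. It is therefore enough to prove that $\Phi(c)-\Phi(c')\le2/D$.

Let $L'$ be the Laplacian matrix of $c$ with the row and column of $v$ deleted, and let $G$ be its inverse. By Lemma~\ref{lem:networks},
\[
r_i\defeq R(v,i)=G_{ii}\qquad\text{and}\qquad R(i,j)=r_i+r_j-2G_{ij}.
\]
Since $L'\one=(c_i)_i$, we have $\sum_jG_{ij}c_j=1$ for every $i$. Let $I$ and $I'$ be independent random points with law $(c_i/D)_i$, and let $\bar r\defeq\EE r_I$. The last identity says that $\EE[G_{II'}\mid I]=\EE[G_{II'}\mid I']=1/D$. In particular $\EE G_{II'}^2\ge1/D^2$, and
\[
\tfrac12\,\EE R(I,I')^2=\EE r_I^2+\bar r^2-\frac{4\bar r}D+2\,\EE G_{II'}^2\ge\EE r_I^2+\bar r^2-\frac{4\bar r}D+\frac2{D^2}.
\]
We conclude that
\[
\Phi(c)-\Phi(c')=D\Big(\EE r_I^2-\tfrac12\,\EE R(I,I')^2\Big)\le\frac{2-(D\bar r-2)^2}{D}\le\frac2D.\qedhere
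\]
\end{proof}

\begin{remark}[Relation with Foster's theorem]
Foster's theorem \cite{Fos49} gives the first moment: $\sum_ec_eR_e=|P|-1$. Since $c_eR_e$ is the probability that $e$ belongs to the weighted random spanning tree \cite[Chapter~4]{LP16}, Proposition~\ref{prop:resistance} has a probabilistic reading. In the resistance metric, the random spanning tree is on average at most twice as long as the shortest one.
\end{remark}

We return to the conductances of Step 2. Let $P$ be a component with at least two points, and let $\Phi_P$ be its contribution to $\Phi(c)$. For $\tau\ge0$, let $\nu(\tau)$ be the number of components of the graph on $P$ formed by all the pairs with $R\le\tau$. By Kruskal's algorithm, the minimal length of a spanning tree of $P$ for $R$ is $\ell_P=\int_0^\infty(\nu(\tau)-1)\,d\tau$.

If $\nu(\tau)\ge2$, each of these components has a boundary of $w$-weight at least $\frac16$, by Proposition~\ref{prop:fibers}(iii). The pairs of $P$ with $R>\tau$ thus have total weight at least $\nu(\tau)/12$. Integrating in $\tau$ gives $\ell_P\le12\sum_{e\subset P}w_eR_e$. By Proposition~\ref{prop:resistance} and Cauchy--Schwarz,
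\[
\Phi_P\le2\ell_P\le24\sum_{e\subset P}w_eR_e\le24\Big(\sum_{e\subset P}\lambda_e\Big)^{1/2}\Phi_P^{1/2}.
\]
So $\Phi_P\le24^2\sum_{e\subset P}\lambda_e$. Summing over the components, we obtain
\begin{equation}\label{eq:Phi}
\Phi(c)^{1/2}\le24 .
\end{equation}

\medskip
\noindent\textit{Step 4: Building the integer plan.}
By Theorem~\ref{thm:round}, \eqref{eq:normb} and \eqref{eq:Phi}, there is an integer flow $y$ supported in $\supp c$ with $\dive y=b$ and $\rad(|y|)\le12+168=180$. Lemma~\ref{lem:flows}(iii) turns it into an integer plan $\pi$ with $|\pi|\preceq|y|$. All the vectors of $Z(|y|)$ are balanced, so \eqref{eq:dominate} and Proposition~\ref{prop:fibers}(i) give
\[
\|M\|_{|\pi|}\le\|M\|_{|y|}\le1.8\cdot180^2\,\|M\|_w\le9\cdot1.8\cdot180^2\,\|M\|_{|x|}\le C_0\|M\|_{|x|}.
\]
This proves Theorem~\ref{thm:general}.\qed

\section{Applications to the cut distance and to Hilbertian costs}\label{sec:applications}

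Each result of Sections~\ref{sec:cut} and~\ref{sec:costs} follows from Theorem~\ref{thm:general} by choosing the kernel $M$ and the flow $x$.

\subsection{The cut distance}\label{sec:cut}

\begin{theorem}[Existence of a nearly optimal permutation for the cut distance]\label{thm:cut}
For every $n\ge1$ and all real symmetric $n\times n$ matrices $A$ and $B$,
\[
\dcut(A,B)\le\hcut(A,B)\le C\,\dcut(A,B),\qquad C\defeq2.4\cdot10^6 .
\]
\end{theorem}
\begin{proof}
Let $X$ be optimal for $\dcut(A,B)$. As in Section~\ref{sec:hilbert}, view it as a plan on $U\sqcup U'$ with divergence $\one_U-\one_{U'}$, and let $M=A\oplus(-B)$. The integer plan given by Theorem~\ref{thm:general} is a permutation $\sigma$. By \eqref{eq:compare},
\[
n^2\,\hcut(A,B)\le\|M\|_\sigma\le C_0\|M\|_X\le4C_0\,n^2\,\dcut(A,B).\qedhere
\]
\end{proof}

\begin{remark}[Directed graphs]
The symmetry of $M$ was used only to obtain \eqref{eq:groth}. Each of the two probability vectors in Lemma~\ref{lem:groth} is at most twice their average, so \eqref{eq:groth} holds for any $M$ with $3.6$ in place of $1.8$. Theorem~\ref{thm:cut} therefore extends to non-symmetric $A$ and $B$, with the constant $2C$.
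\end{remark}

\subsection{Hilbertian costs}\label{sec:costs}

The first consequence is an approximate Birkhoff theorem for a transport cost that is robust to the choice of a one-dimensional projection. It is an $L^1$ analogue of a cost introduced by Paty and Cuturi \cite{PC19}.

\begin{corollary}[Projection-robust transport]
Let $p_1,\dots,p_n$ and $q_1,\dots,q_n$ be points of a real Hilbert space, and let $X$ be doubly stochastic. There exists a permutation $\sigma$ such that
\[
\sup_{|\theta|\le1}\ \sum_i|\langle\theta,p_i-q_{\sigma(i)}\rangle|\le\sqrt{C_0}\ \sup_{|\theta|\le1}\ \sum_{i,j}X_{ij}\,|\langle\theta,p_i-q_j\rangle| .
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:general} to the Gram matrix of the $2n$ points, and use Proposition~\ref{prop:hilbert}.
\end{proof}

The second one states that, in any network, integer charges can be paired at a total resistance comparable to their energy.

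\begin{corollary}[Pairing of integer charges]
Let $c$ be a connected weight and $b$ an integer vector with $b(V)=0$. One can write $b=\sum_k(\one_{u_k}-\one_{v_k})$, with $b(u_k)>0>b(v_k)$, in such a way that
\[
\sum_kR(u_k,v_k)\le C_0\|b\|^2 .
\]
\end{corollary}
\begin{proof}
Let $M$ be the pseudo-inverse of the Laplacian of $c$, and let $x$ be the electrical flow of $b$. Then $\|M\|_{|x|}=\rad(|x|)^2\le\|b\|^2$ by \eqref{eq:rad}. Decompose the plan $\pi$ of Theorem~\ref{thm:general} into unit transfers $u_k\to v_k$. Every signed sum $\sum_k\pm(\one_{u_k}-\one_{v_k})$ lies in $Z(|\pi|)$. Averaging its squared norm over the signs gives $\sum_kR(u_k,v_k)\le\|M\|_{|\pi|}$.
\end{proof}

\subsection{Complementary study of the constant}

We now show that the constant of Conjecture~\ref{conj} is too small for the class of graphs covered by Proposition~\ref{prop:BCL} and Theorem~\ref{thm:cut}.

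\begin{proposition}[Failure of the factor $2$ for weighted graphs]\label{prop:lower}
Let $n=3$ and $\eta=1/54$, and set
\[
A\defeq\diag(1,1,1-\eta),\qquad B\defeq\Big(\frac23-\frac\eta9\Big)J-A .
\]
Then $\hcut(A,B)>2\,\dcut(A,B)$.
\end{proposition}

\begin{proof}
For every permutation $\sigma$, there is an index $i$ with $i\ne3$ and $\sigma(i)\ne3$. Then $A_{ii}-B_{\sigma(i)\sigma(i)}=\frac43+\frac\eta9$, so $9\hcut(A,B)>\frac43$. It remains to show that $9\,d_\square(A,B;J/3)\le\frac23$.

For $S\subset[3]^2$, let $r_S$ and $q_S$ be the vectors of row means and column means of the matrix $\one_S$. Let $\Pi\defeq\mathrm{Id}-J/3$. For $X=J/3$, the double sum in Definition~\ref{def:cut} equals $\Sigma\defeq\Sigma_0-\eta\Sigma_1$, where
\begin{align*}
\Sigma_0&\defeq\langle\Pi r_S,\Pi r_T\rangle+\langle\Pi q_S,\Pi q_T\rangle,\\
\Sigma_1&\defeq r_S(3)r_T(3)+q_S(3)q_T(3)-\tfrac1{81}|S||T| .
\end{align*}
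Note that $\Sigma_0$ is a multiple of $\frac1{27}$ and that $|\Sigma_1|\le2$.

Suppose first that $S=I\times[3]$ and $T=I'\times[3]$ are both unions of rows. Then
\[
\Sigma=|I\cap I'|-\tfrac13|I||I'|-\eta\,\one_{\{3\in I\cap I'\}}.
\]
The sum of the first two terms lies in $[-\frac23,\frac23]$, and it is at least $-\frac13$ when $I$ meets $I'$. So $|\Sigma|\le\frac23$. The same holds if $S$ and $T$ are both unions of columns.

In all other cases, we claim that $|\Sigma_0|<\frac23$. This is enough, since it implies $|\Sigma|\le\frac{17}{27}+2\eta=\frac23$. If one set is a union of rows and the other a union of columns, then $\Sigma_0=0$. For the remaining cases, let $Q(S)\defeq|\Pi r_S|^2+|\Pi q_S|^2$, so that $\Sigma_0^2\le Q(S)Q(T)$. Unions of rows and unions of columns satisfy $Q(S)\le\frac23$. We check that every other set satisfies $Q(S)<\frac23$.

Decompose $\one_S$ orthogonally into its mean, a centered function of the row, a centered function of the column, and a remainder $z$. Taking squared norms,
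\[
3Q(S)+\sum_{i,j}z_{ij}^2=\frac{|S|(9-|S|)}9\le\frac{20}9 .
\]
If $S$ is neither a union of rows nor a union of columns, some $2\times2$ submatrix of $\one_S$ has a non-zero alternating sum. This sum is an integer and equals the corresponding sum for $z$, so $\sum_{i,j}z_{ij}^2\ge\frac14$. Hence $3Q(S)\le\frac{71}{36}<2$.
\end{proof}

\appendix
\section{Standard facts}\label{app:standard}

\subsection{Flows and networks}

\begin{lemma}[Flows]\label{lem:flows}
Let $b\in\RR^V$ satisfy $b(V)=0$.
\begin{enumerate}[(i)]
\item One has $b\in Z(w)$ if and only if $|b(Q)|\le w(Q,V\setminus Q)$ for all $Q\subset V$.
\item If $b$ is integer-valued and $\dive x=b$, there is an integer flow $y$ with $\dive y=b$ and $\lfloor x_e\rfloor\le y_e\le\lceil x_e\rceil$ for all $e$.
\item If $\dive x=b$, there is a plan $\pi$ with $\dive\pi=b$ and $|\pi|\preceq|x|$. It can be chosen integer if $x$ is.
\end{enumerate}
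\end{lemma}
\begin{proof}
Items (i) and (ii) are Gale's theorem and the integrality theorem for flows \cite[Chapter~11]{Sch03}. For (iii), decompose $x$ into cycles and paths from $\{b>0\}$ to $\{b<0\}$, all following the direction of $x$. Their values can be taken integer if $x$ is. Discard the cycles, and replace each path by the pair formed by its endpoints. By the triangle inequality, $\sum_e|\pi_e||df_e|\le\sum_e|x_e||df_e|$ for every $f$. These are the support functions of $Z(|\pi|)$ and $Z(|x|)$.
\end{proof}

\begin{lemma}[Networks, see {\cite[Chapter~2]{LP16}}]\label{lem:networks}
Let $c$ be a weight, $L\defeq\sum_ec_e\beta_e\beta_e^\top$ its Laplacian, and $L^+$ the pseudo-inverse of $L$. For every balanced vector $a$,
\[
\|a\|^2=a^\top L^+a=\min\Big\{\sum_{e\in\supp c}x_e^2/c_e\ \Big|\ x\text{ supported in }\supp c,\ \dive x=a\Big\}.
\]
The minimizer is called the \emph{electrical flow} of $a$. If $c$ is connected and $v\in V$, the matrix obtained from $L$ by deleting the row and column of $v$ has an inverse $G$, and $\|a\|^2=\sum_{i,j\ne v}a(i)G_{ij}a(j)$.
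\end{lemma}

\subsection{Two inequalities}

\begin{lemma}[Grothendieck's theorem, see {\cite[Section~2]{Pis12}}]\label{lem:groth}
For every real square matrix $N$, there are probability vectors $\mu$ and $\mu'$ such that
\[
|s^\top Ns'|\le K_G\,\|N\|_{\infty\to1}\Big(\sum_e\mu_es_e^2\Big)^{1/2}\Big(\sum_e\mu'_es_e'^2\Big)^{1/2}\qquad\text{for all }s,s'.
\]
The real Grothendieck constant satisfies $K_G\le\pi/(2\log(1+\sqrt2))<1.79$ \cite{Kri79}.
\end{lemma}

\begin{lemma}[Contraction principle, see {\cite[Section~4.2]{LT91}} and {\cite[Lemma~26.9]{SB14}}]\label{lem:contraction}
Let $H\subset\RR^m$ be bounded and non-empty, and let $\eps_1,\dots,\eps_m$ be independent uniform signs. Then
\[
\EE\sup_{h\in H}\sum_i\eps_i|h_i|\le\EE\sup_{h\in H}\sum_i\eps_ih_i .
\]
\end{lemma}

\begin{thebibliography}{BCL+08}

\bibitem[ACR23]{ACR23} N.~Anari, M.~Charikar and P.~Ramakrishnan. Distortion in metric matching with ordinal preferences. In \emph{ACM Conference on Economics and Computation}, 2023.

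\bibitem[AN06]{AN06} N.~Alon and A.~Naor. Approximating the cut-norm via Grothendieck's inequality. \emph{SIAM J. Comput.} 35 (2006).

\bibitem[AO15]{AO15} N.~Anari and S.~Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. In \emph{IEEE Symposium on Foundations of Computer Science}, 2015.

\bibitem[BCL+08]{BCL08} C.~Borgs, J.~T.~Chayes, L.~Lov\'asz, V.~T.~S\'os and K.~Vesztergombi. Convergent sequences of dense graphs I: Subgraph frequencies, metric properties and testing. \emph{Adv. Math.} 219 (2008).

\bibitem[DLV22]{DLV22} T.~Dumont, T.~Lacombe and F.-X.~Vialard. On the existence of Monge maps for the Gromov--Wasserstein problem. arXiv:2210.11945, 2022.

\bibitem[FK99]{FK99} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19 (1999).

\bibitem[Fos49]{Fos49} R.~M.~Foster. The average impedance of an electrical network. In \emph{Reissner Anniversary Volume: Contributions to Applied Mechanics}, 1949.

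\bibitem[Jan13]{Jan13} S.~Janson. \emph{Graphons, cut norm and distance, couplings and rearrangements}. NYJM Monographs 4, 2013.

\bibitem[Kon76]{Kon76} H.~Konno. Maximization of a convex quadratic function under linear constraints. \emph{Math. Programming} 11 (1976).

\bibitem[Kri79]{Kri79} J.-L.~Krivine. Constantes de Grothendieck et fonctions de type positif sur les sph\`eres. \emph{Adv. Math.} 31 (1979).

\bibitem[Lau05]{Lau05} L.~C.~Lau. Packing Steiner forests. In \emph{Integer Programming and Combinatorial Optimization}, 2005.

\bibitem[Lov12]{Lov12} L.~Lov\'asz. \emph{Large networks and graph limits}. AMS Colloquium Publications 60, 2012.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge University Press, 2016.

\bibitem[LT91]{LT91} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach spaces}. Springer, 1991.

\bibitem[M\'em11]{Mem11} F.~M\'emoli. Gromov--Wasserstein distances and the metric approach to object matching. \emph{Found. Comput. Math.} 11 (2011).

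\bibitem[ML18]{ML18} H.~Maron and Y.~Lipman. (Probably) concave graph matching. In \emph{Advances in Neural Information Processing Systems}, 2018.

\bibitem[PC19]{PC19} F.-P.~Paty and M.~Cuturi. Subspace robust Wasserstein distances. In \emph{International Conference on Machine Learning}, 2019.

\bibitem[Pik10]{Pik10} O.~Pikhurko. An analytic approach to stability. \emph{Discrete Math.} 310 (2010).

\bibitem[Pis12]{Pis12} G.~Pisier. Grothendieck's theorem, past and present. \emph{Bull. Amer. Math. Soc.} 49 (2012).

\bibitem[RV07]{RV07} M.~Rudelson and R.~Vershynin. Sampling from large matrices: An approach through geometric functional analysis. \emph{J. ACM} 54 (2007).

\bibitem[SB14]{SB14} S.~Shalev-Shwartz and S.~Ben-David. \emph{Understanding machine learning}. Cambridge University Press, 2014.

\bibitem[Sch03]{Sch03} A.~Schrijver. \emph{Combinatorial optimization: Polyhedra and efficiency}. Springer, 2003.

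\bibitem[SS11]{SS11} D.~A.~Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40 (2011).

\bibitem[SVP21]{SVP21} T.~S\'ejourn\'e, F.-X.~Vialard and G.~Peyr\'e. The unbalanced Gromov Wasserstein distance: Conic formulation and relaxation. In \emph{Advances in Neural Information Processing Systems}, 2021.

\end{thebibliography}

\end{document}
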